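# The Manin–Peyre conjecture for quartic del Pezzo surfaces with a conic and for Châtelet surfaces over number fields

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove Manin's conjecture, with Peyre's constant, for every smooth quartic del Pezzo surface containing a conic and for every Châtelet surface. The result holds over any number field and for any anticanonical height. We also prove that the rational points are equidistributed in the Brauer–Manin set.

## 1. Introduction

### 1.1. Results

Let $k$ be a number field with adèle ring $\mathbf A$, and let $|\cdot|_v$ be the module of $k_v$. Choose Haar measures on the $k_v$ so that each $\mathcal O_v$ and $\mathbf A/k$ have volume 1.

Let $X/k$ be a smooth projective geometrically rational surface, with a continuous adelic metric on $\omega_X^{-1}$. Following Peyre [P], the metric defines a height $H$, measures $\tau_v$ on $X(k_v)$, and the Tamagawa measure
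$$\tau=L^*(1,\operatorname{Pic}\overline X)\prod_v L_v(1,\operatorname{Pic}\overline X)^{-1}\tau_v .$$
Here $L^*$ is the leading Laurent coefficient, and $L_v=1$ at infinite places. Put $\rho=\operatorname{rank}\operatorname{Pic}X$ and $\beta(X)=\#H^1(k,\operatorname{Pic}\overline X)$. Put $\alpha(X)=\operatorname{vol}\mathcal P$, where
$$\mathcal P=\{y\in\operatorname{Hom}(\operatorname{Pic}X,\mathbb R): y(-K_X)=1,\ y(D)\ge0\text{ for all effective }D\}.$$
The measure $\operatorname{vol}$ is the quotient by $dy(-K_X)$ of the Lebesgue measure giving $\operatorname{Hom}(\operatorname{Pic}X,\mathbb Z)$ covolume 1.

**Theorem A.** *Let $X/k$ be one of the following.*

1. *A smooth del Pezzo surface of degree 4 containing a smooth conic defined over $k$. Let $U$ be the complement of the 16 lines.*
2. *A Châtelet surface, that is, the standard conic bundle model (see [B]) of $y^2-az^2=p(x)$, where $a\in k^\times$ is not a square and $p$ is separable of degree 3 or 4. Let $U=X$.*

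*Then, for every adelic metric and every continuous $f:X(\mathbf A)\to\mathbb R$,*
$$\lim_{B\to\infty}\frac1{B(\log B)^{\rho-1}}\sum_{\substack{P\in U(k)\\ H(P)\le B}}f(P)=\alpha(X)\beta(X)\int_{X(\mathbf A)^{\rm Br}}f\,d\tau .$$

The case $f=1$ is the conjecture of Manin [FMT] and Peyre. The theorem covers every split quartic del Pezzo surface. It also covers surfaces that are not $k$-rational and surfaces that fail weak approximation.

A quartic del Pezzo surface has ten geometric conic classes. Hence *every* smooth quartic del Pezzo surface with a $k$-point satisfies the conjecture over all number fields containing a suitable extension of $k$ of degree at most 10.

The method also removes the Galois hypothesis from a theorem of Heath-Brown and Loughran.

**Theorem B.** *Let $X\subset\mathbb P^2\times\mathbb P^1$ be a smooth surface of bidegree $(2,1)$ over $\mathbb Q$, that is, a quintic del Pezzo surface with a conic bundle. The Manin–Peyre conjecture holds on the complement of the lines, for the product of the standard heights.*

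### 1.2. Previous results

*Smooth quartic del Pezzo surfaces.* Over number fields, the conjecture was to our knowledge known for a single surface over $\mathbb Q$, by de la Bretèche and Browning [BB1]. For surfaces with a conic over $\mathbb Q$, Browning and Sofos [BS1] proved upper and lower bounds of the right order, after upper bounds of Salberger and Leung. Frei, Loughran and Sofos [FLS] proved sharp lower bounds over number fields when the Picard rank is large enough. For split surfaces over $\mathbb F_q(t)$, see [DLTT].

*Châtelet surfaces.* Browning [B] proved the sharp upper bound for $k=\mathbb Q$ and $a<0$. The case $k=\mathbb Q$, $a=-1$ was treated in [BBP, BB2, BT2, De]. Woo [W] proved an asymptotic formula for all Châtelet surfaces over $\mathbb Q$. It concerns one particular height, and its constant is not identified with Peyre's in general.

*Quintic surfaces with a conic bundle.* Heath-Brown and Loughran [HL] proved Theorem B when the Galois group is $A_4$ or $S_4$, and obtained the order of magnitude in general. Their paper also surveys the split and nearly split cases known earlier.

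Unlike several of these works, we give no explicit error term. We do not treat quartic surfaces with no conic over $k$.

### 1.3. Method

We count points on the fibres of a conic bundle, as Salberger and Browning did. One cannot simply add up the Peyre constants of the fibres of height at most $\sqrt B$. For a split quartic surface this would give $1/160$ in place of $\alpha=1/180$.

Instead we attach to each fibre a family of rank two lattices, indexed by divisors of its discriminant. Such decompositions go back to Heath-Brown; see [H]. We show that, with negligible exceptions, a lattice fails to give its expected count only when a line on $X$ supplies a short vector. The resulting conditions on the divisors are exactly the missing faces of $\mathcal P$.

We then evaluate the divisor sums with these conditions. The terms of Dirichlet's hyperbola method correspond to Brauer classes. Local densities outside a finite set of places $S$ are needed only approximately, because we let $S$ grow at the end.

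We use several known ideas:

- the passage to ideals in the residue fields of the degenerate fibres [BS1];
- Daniel's approach to the level of distribution [Da];
- the Shiu–Nair–Tenenbaum method [Sh, NT, BS2];
- the use of a twisted Hooley function with Cauchy's inequality [BT1, BT2];
- the division of the effective cone according to the hyperbola method [HL].

## 2. Geometry

Let $X$ be as in Theorem A or B. We may assume $X(\mathbf A)\neq\emptyset$. Fix a conic bundle $\pi:X\to\mathbb P^1$, the standard one in the Châtelet case. Let $F$ be the fibre class. There are $n\in\{3,4\}$ degenerate geometric fibres. Choose the coordinate $z$ on $\mathbb P^1$ so that the fibre at infinity is smooth.

The degenerate fibres lie over closed points $z=\theta_i$, for $1\le i\le r$, with residue fields $k_i=k(\theta_i)$ of degree $n_i$. The two components over $\theta_i$ are defined over a field $k_i(\sqrt{a_i})$. Let $\chi_i$ be the character of this extension of $k_i$. Call $i$ *split* if the extension is trivial. In that case take $a_i=1$ and write the closed fibre as $E_i+E_i'$.

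We use the standard description of the Picard and Brauer groups of a conic bundle ([FLS, §2], [CS, §11.3]). First,
$$\rho=2+\#\{i\text{ split}\},\qquad L(s,\operatorname{Pic}\overline X)=\zeta_k(s)^2\prod_iL(s,\chi_i).\tag{2.1}$$
Next, let $\mathcal I$ be the group, under symmetric difference, of sets $I$ of non-split indices for which $a_I=\prod_{i\in I}N_{k_i/k}a_i$ is a square in $k$. For $I\in\mathcal I$ the class
$$\mathcal A_I=\sum_{i\in I}\operatorname{Cor}_{k_i/k}(z-\theta_i,a_i)$$
lies in $\operatorname{Br}X$. This gives a surjection $\mathcal I\to\operatorname{Br}X/\operatorname{Br}k\cong H^1(k,\operatorname{Pic}\overline X)$. Its kernel is generated by the set of all non-split indices.

On the hyperplane $y(-K_X)=1$ we use the coordinates $t=y(F)$ and $t_i=y(E_i)$ for split $i$. Write $\operatorname{Leb}$ for Lebesgue measure in these coordinates. Then
$$\tfrac12\,\#\mathcal I\cdot\operatorname{Leb}=\beta(X)\operatorname{vol}.\tag{2.2}$$
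Indeed, if some index is non-split, then $\pi$ has no section. The classes $-K_X,F,E_i$ then form a basis of $\operatorname{Pic}X$, and $\#\mathcal I=2\beta(X)$. If all indices are split, the Brauer class of the generic fibre is constant and locally trivial, so $\pi$ has a section. These classes then span a subgroup of index 2, and $\#\mathcal I=\beta(X)=1$.

Let $\mathcal Z$ be the set of $(-1)$-curves that are sections of $\pi$ and are defined over $k$. Put
$$\mathcal C=\{0\le t\le\tfrac12,\ 0\le t_i\le n_it\},\qquad \mathcal P_\pi=\{y\in\mathcal C:y(Z)\ge0\text{ for all }Z\in\mathcal Z\}.$$

**Lemma 2.1.** *We have $\mathcal P_\pi=\mathcal P\cap\{t\le\frac12\}$. For a Châtelet surface, $\mathcal P_\pi=\mathcal P$.*

*Proof.* Extend $y$ to a Galois-invariant functional on $\operatorname{Pic}\overline X$. The geometric effective cone is generated by the negative curves [DJT]. The inequalities $t\ge0$ and $0\le t_i\le n_it$ say exactly that $y$ is non-negative on all components of fibres.

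On a Châtelet surface, $-K_X=2F+Z_++Z_-$, where $Z_\pm$ are disjoint conjugate sections. Any other negative curve $C$ has $2F\cdot C\le-K_X\cdot C\le1$, so it is vertical. Since $y(Z_\pm)=\frac12-t$, the lemma follows in this case.

In the del Pezzo cases every non-vertical line $Z$ is a section. Let $D_Z$ be the sum of the $n$ components of degenerate geometric fibres that miss $Z$. Intersecting with $Z$ and with the components of fibres shows that
$$2Z=-K_X-3F+D_Z.\tag{2.3}$$
Suppose $Z$ has a conjugate $Z'\ne Z$. Then $(D_Z-D_{Z'})^2=4(Z-Z')^2\le-8$. Each fibre in which $D_Z$ and $D_{Z'}$ differ contributes $-4$, so they differ in at least two fibres. For $y\in\mathcal C$ this gives
$$4y(Z)=2-6t+y(D_Z+D_{Z'})\ge2-4t\ge0 .$$
So only the lines in $\mathcal Z$ impose further conditions. ∎

Let $U_\pi$ be the complement of the degenerate fibres and the curves in $\mathcal Z$. The sets $U_\pi(k)$ and $U(k)$ differ by a finite set, since an irreducible geometric curve not defined over $k$ contains only finitely many $k$-points.

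## 3. Lattices

Let $S$ be a finite set of places, containing the infinite ones, such that the ring $\mathcal O$ of $S$-integers is principal. Implied constants may depend on $X$, the metric and $S$. We write $q_v$ for the size of the residue field at $v$. For an ideal, $\omega$ is its number of prime factors and $\sigma_0$ its number of divisors. A subscript $S$ on a zeta or $L$-function means that the factors above $S$ are omitted.

Put $k_S=\prod_{v\in S}k_v$ and $\Omega=\prod_{v\in S}(k_v^2\smallsetminus0)$, and set
$$|a|=\prod_{v\in S}|a|_v,\qquad\|\xi\|=\prod_{v\in S}\|\xi\|_v,\qquad \|\xi\|_v=\max(|\xi_1|_v,|\xi_2|_v).$$
For $T>0$, let $\iota(T)\in k_S^\times$ be $T^{1/[k:\mathbb Q]}$ at infinite places and $1$ at finite places. Thus $|\iota(T)|=T$.

A point $x\in\mathbb P^1(k)$ is represented by a primitive $\xi\in\mathcal O^2$, unique up to $\mathcal O^\times$, and its height is $h(x)=\|\xi\|$. The anticanonical height $h^2$ corresponds to the measures $\mu_v=dz/\max(1,|z|_v)^2$. A subscript $S$ on a measure denotes the product over $v\in S$.

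For a function $\varphi$ on $\Omega/\mathcal O^\times$, put $M(\varphi)=\zeta_S(2)^{-1}\int_{\Omega/\mathcal O^\times}\varphi\,d\xi$. If $\varphi(\xi)=\varphi_0([\xi],\|\xi\|^2)$, then
$$M(\varphi)=\gamma_S\int_0^\infty\!\!\int_{\mathbb P^1(k_S)}\varphi_0\,d\mu_S\,du,\qquad\gamma_S=\frac{\zeta_S^*(1)}{2\zeta_S(2)}.\tag{3.1}$$
To see this, write $\xi=a(z,1)$, so that $d\xi=|a|\,da\,dz$, and use that $\{|a|\le Y\}/\mathcal O^\times$ has volume $\zeta_S^*(1)Y$.

Call a family of functions on $\Omega/\mathcal O^\times$ *uniform* if it is uniformly bounded and supported in a fixed compact set, and if on compact subsets of $\Omega$ it is uniformly Lipschitz at the infinite places and uniformly locally constant at the finite places.

A *lattice* is a set $\Gamma=g\mathcal O^2$ with $g\in GL_2(k_S)$. Put
$$\det\Gamma=|\det g|,\qquad\lambda_1(\Gamma)=\min_{\xi\in\Gamma\smallsetminus0}\|\xi\|,\qquad\lambda_2(\Gamma)=\det\Gamma/\lambda_1(\Gamma).$$
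Lattice vectors are always counted modulo $\mathcal O^\times$.

**Lemma 3.1.**

(a) *We have $\lambda_1\ll\lambda_2$. If $\xi,\xi'\in\Gamma$ are independent, then $\|\xi\|\,\|\xi'\|\gg\det\Gamma$.*

(b) *The number of primitive $\xi\in\Gamma$ with $\|\xi\|\le Y$ is $O(1+Y^2/\det\Gamma)$.*

(c) *Let $\Gamma\subset\Gamma_0$ be lattices with $\Gamma_0/\Gamma\cong\mathcal O/\mathfrak m$ and $\lambda_2(\Gamma)\le1$. Put $\eta=1/(8[k:\mathbb Q])$. For $\varphi$ in a uniform family and any $\varepsilon>0$,*
$$\sum_{\substack{\xi\in\Gamma\\ \text{primitive in }\Gamma_0}}\varphi(\xi)=\frac1{\det\Gamma}\Big(M(\varphi)\prod_{v\mid\mathfrak m}\frac{q_v}{q_v+1}+O_\varepsilon\big((1+\varepsilon)^{\omega(\mathfrak m)}\lambda_2(\Gamma)^\eta\big)\Big).$$

*Proof.* Part (a) follows from Minkowski's theorem and from $|\det(\xi,\xi')|\ge\det\Gamma$.

Complete a shortest vector $\xi_0$ to a basis and apply the Iwasawa decomposition. The groups $\{|a|=1\}/\mathcal O^\times$ and $k_S/\mathcal O$ are compact, and $\lambda_1\ll\lambda_2$. Hence
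$$\Gamma=g_0\big(\iota(\lambda_1)\mathcal O\oplus\iota(\lambda_2)\mathcal O\big)\tag{3.2}$$
with $g_0$ in a fixed compact subset of $GL_2(k_S)$.

For (b), rescale so that $Y=1$. If $\lambda_2$ is large, then by (a) only $\xi_0$ can be counted. Otherwise $\lambda_1\ll\lambda_2\ll1$. Each class counted has a representative in a fixed compact subset of $k_S^2$, and by (3.2) this set contains $O(1/\lambda_1\lambda_2)$ lattice points.

For (c), write $d=[k:\mathbb Q]$, $\lambda=\lambda_2(\Gamma)$ and $R=1/\det\Gamma$. Then $1/\lambda_1=R\lambda$ and $R\lambda^2\gg1$. Using a fixed partition of unity, lift $\varphi$ to a compactly supported function on $\Omega$. By (3.2), its sum over $\Gamma$ is a Riemann sum of mesh $O(\lambda^{1/d})$. Thus
$$\sum_{\xi\in\Gamma\smallsetminus0}\varphi(\xi)=R\Big(\int\varphi+O(\lambda^{1/d})\Big).\tag{3.3}$$
The line $k\xi_0$ contains $O(R\lambda)$ lattice vectors of bounded norm. We discard them from all sums below.

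Put $Y=\lambda^{-1/(2d)}$. For a squarefree ideal $\mathfrak c$, the lattice $\Gamma_{\mathfrak c}=\Gamma\cap\mathfrak c\Gamma_0$ has index $i(\mathfrak c)=N\mathfrak c^2/N(\mathfrak c+\mathfrak m)$ in $\Gamma$. Also $\lambda_2(\Gamma_{\mathfrak c})\le i(\mathfrak c)\lambda$. For $N\mathfrak c\le Y$, (3.3) therefore gives
$$\sum_{\xi\in\Gamma_{\mathfrak c}}\varphi(\xi)=\frac R{i(\mathfrak c)}\int\varphi+O(R\lambda^{1/d}),\tag{3.4}$$
and likewise for $|\varphi|$.

Let $\mathfrak c(\xi)$ be the content of $\xi$ in $\Gamma_0$. We replace the indicator of $\mathfrak c(\xi)=\mathcal O$ by the truncated Möbius sum $\sum_{\mathfrak c\mid\mathfrak c(\xi),\,N\mathfrak c\le Y}\mu(\mathfrak c)$. Pair $\mathfrak c$ with $\mathfrak c\mathfrak p$, where $\mathfrak p$ is a prime factor of $\mathfrak c(\xi)$ of least norm. This shows that the error is at most
$$\#\{\text{squarefree }\mathfrak c\mid\mathfrak c(\xi):\sqrt Y<N\mathfrak c\le Y\}+\mathbf 1\big[v\mid\mathfrak c(\xi)\text{ for some }v\text{ with }q_v>Y\big].$$
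We have
$$\sum_{N\mathfrak c>\sqrt Y}\frac{\mu^2(\mathfrak c)}{i(\mathfrak c)}\ll Y^{-1/4}\prod_{v\mid\mathfrak m}(1+q_v^{-1/2}),\qquad \sum_{\mathfrak c}\frac{\mu(\mathfrak c)}{i(\mathfrak c)}=\frac1{\zeta_S(2)}\prod_{v\mid\mathfrak m}\frac{q_v}{q_v+1}.$$
By (3.4), the truncated sum gives the main term with an acceptable error, and the first of the two error terms is acceptable.

For the second, write $\xi=c\xi'$ with $\xi'$ primitive in $\Gamma$. By (a), $|c|\ll1/\lambda$. Either $v\mid c$, or $v\mid\mathfrak m$ and $\xi'$ lies in the sublattice $\Gamma_v$ of index $q_v$. By (b), the number of such $\xi$ is
$$\ll\sum_{Y<|c|\ll1/\lambda}\Big(1+\frac R{|c|^2}\Big)+\omega(\mathfrak m)\sum_{|c|\ll1/\lambda}\Big(1+\frac R{|c|^2Y}\Big)\ll(1+\omega(\mathfrak m))\Big(R\lambda+\frac RY\Big).$$
This is also acceptable. ∎

## 4. Points on a fibre

### 4.1. Notation

Fix a set $S_0$ as in §3, so large that the following hold outside $S_0$.

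- Each $q_v$ is odd and greater than 5.
- The conic bundle, its degenerate fibres and the sections in $\mathcal Z$ have good reduction.
- The metric is the model metric.
- The $\theta_i$ are integral. The $a_i$ and the discriminant of $\prod_iN_{k_i/k}(z-\theta_i)$ are units.

From now on $S\supset S_0$.

Let $\mathfrak O$ be the product of the rings of $S$-integers of the $k_i$. Its ideals of finite index are tuples $\mathfrak a=(\mathfrak a_1,\dots,\mathfrak a_r)$. We put $N\mathfrak a=\prod N\mathfrak a_i$ and $\chi(\mathfrak a)=\prod\chi_i(\mathfrak a_i)$.

Write $\xi^{(i)}=\xi_1-\theta_i\xi_2$. *In all sums below, $x\in\mathbb P^1(k)$ is a point whose fibre $X_x$ is smooth.* If $\xi$ is a primitive representative of $x$, let $\mathfrak n(x)$ be the ideal with components $\mathfrak n_i(x)=(\xi^{(i)})$.

Call $\mathfrak a$ *admissible* if $\mathcal O\to\mathfrak O/\mathfrak a$ is onto. Equivalently, its prime factors have degree one over $k$ and lie over distinct places of $k$. Every divisor of $\mathfrak n(x)$ is admissible, because $\mathfrak O=\mathcal O[\theta]$ and $\theta\equiv\xi_1/\xi_2$ modulo $\mathfrak n(x)$. For admissible $\mathfrak a$, the lattice
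$$\Lambda_{\mathfrak a}=\{\xi\in\mathcal O^2:\xi^{(i)}\in\mathfrak a_i\text{ for all }i\}$$
has a cyclic quotient module $\mathcal O^2/\Lambda_{\mathfrak a}$ of order $N\mathfrak a$. Put
$$\mathsf p(\mathfrak a)=\frac1{N\mathfrak a}\prod_{\mathfrak p\mid\mathfrak a}\frac{N\mathfrak p}{N\mathfrak p+1}$$
for admissible $\mathfrak a$, and $\mathsf p(\mathfrak a)=0$ otherwise.

Let $\mathcal V(x)$ be the set of $\mathfrak d\mid\mathfrak n(x)$ such that $\operatorname{ord}_{\mathfrak p}\mathfrak d=\frac12\operatorname{ord}_{\mathfrak p}\mathfrak n(x)$ whenever $\chi(\mathfrak p)=-1$. Then
$$\#\mathcal V(x)=\varpi(\mathfrak n(x)),\qquad\text{where }\varpi(\mathfrak a)=\sum_{\mathfrak d\mid\mathfrak a}\chi(\mathfrak d).$$
Finally put
$$\delta_v(x)=\|\xi\|_v^{-n}\prod_i|N\xi^{(i)}|_v,\qquad W(x)=\prod_{v\in S}(1+|\log\delta_v(x)|).$$
Let $\mathcal G\subset\mathbb P^1(k_S)$ be the open set where all the $\delta_v$ are non-zero. On compact subsets of $\mathcal G$ we have $N\mathfrak n_i(x)\asymp h(x)^{n_i}$.

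### 4.2. Local structure

Give $\omega_{X/\mathbb P^1}^{-1}$ the quotient of the metrics on $\omega_X^{-1}$ and $\pi^*\omega_{\mathbb P^1}^{-1}$. This metric defines measures $\nu_{x,v}$ on $X_x(k_v)$, and
$$\tau_v=\int\nu_{x,v}\,d\mu_v(x),\qquad H(P)=h(x)^2\prod_v\Big(\frac{d\nu_{x,v}}{dz}(P)\Big)^{-1}.\tag{4.1}$$
Here $z$ is any $k$-rational local coordinate on $X_x$ at $P\in X_x(k)$. Call a measure on $X_x(k_v)$ *standard* if it corresponds to $\mu_v$ under a $k_v$-isomorphism $X_x\cong\mathbb P^1$. We compare measures by comparing their continuous densities.

On a smooth plane conic $Q(y_0,y_1,y_2)=0$ there is the residue measure
$$\nu_Q=\Big|\frac{y_0\,dy_1-y_1\,dy_0}{\partial Q/\partial y_2}\Big|_v\Big/\max_j|y_j|_v .$$

Let $v\notin S$. Then $\nu_{x,v}=\nu_Q$, where $Q$ is a primitive equation for the fibre in the model. If no prime above $v$ divides $\mathfrak n(x)$, the model of the fibre is $\mathbb P^1_{\mathcal O_v}$, and $\nu_{x,v}$ is standard.

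Otherwise exactly one prime $\mathfrak p$ above $v$ divides $\mathfrak n(x)$, say to order $e$. We may take $Q=y_1^2-ay_2^2-cy_0^2$, where $v(c)=e$ and $a$ is a unit that is a square exactly when $\chi(\mathfrak p)=1$.

*Case $\chi(\mathfrak p)=-1$.* If $e$ is odd, there is no $k_v$-point. If $e$ is even, substitute $y_0'=by_0$ with $v(b)=e/2$. The new equation has smooth reduction. On $k_v$-points, the numerator and denominator of $\nu_Q$ are both multiplied by $|b|_v$. So $\nu_{x,v}$ is standard. Put $j_{\mathfrak p}(P)=e/2$.

*Case $\chi(\mathfrak p)=1$.* Take instead $Q=y_1y_2-cy_0^2$, parametrised by $(y_0,y_1,y_2)=(z,z^2,c)$. Then
$$\nu_Q=\frac{dz}{\max(|z|_v,|z|_v^2,|c|_v)}.\tag{4.2}$$
For $b\in k_v^\times$, the measure $\mu^{(b)}=|b|_v\,dz/\max(|b|_v,|z|_v)^2$ is standard. Put $j_{\mathfrak p}(P)=\min(e,\max(0,v(z)))$. For $0\le v(b)\le e$, direct comparison gives
$$\frac{d\mu^{(b)}}{d\nu_{x,v}}(P)=q_v^{-|v(b)-j_{\mathfrak p}(P)|}.\tag{4.3}$$
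If $P$ reduces to a smooth point, then $j_{\mathfrak p}(P)=e$ on the component $y_1=0$, and $j_{\mathfrak p}(P)=0$ on the other. When $\mathfrak p$ belongs to a split index $i$, we choose coordinates so that $y_1=0$ is the component lying in the reduction of $E_i$.

For $P\in X_x(k)$ put $\mathfrak d(P)=\prod\mathfrak p^{j_{\mathfrak p}(P)}\in\mathcal V(x)$. For any $\mathfrak d\in\mathcal V(x)$ put
$$H_{\mathfrak d}(P)=H(P)\prod_{\mathfrak p\mid\mathfrak n(x)}N\mathfrak p^{\,|\operatorname{ord}_{\mathfrak p}\mathfrak d-j_{\mathfrak p}(P)|}.\tag{4.4}$$
Thus $H_{\mathfrak d}(P)\ge H(P)$, with equality exactly when $\mathfrak d=\mathfrak d(P)$. By (4.3), $H_{\mathfrak d}$ is obtained from the height in (4.1) by using a standard measure at every $v\notin S$.

Now choose standard measures at the places of $S$ as well, and let $H^\circ$ be the resulting height. Relative to a $k$-isomorphism $X_x\cong\mathbb P^1$, the chosen local isomorphisms are given by an element $(g_v)\in GL_2(\mathbf A)$. Since $\mathcal O$ is principal, we can change the $k$-isomorphism so that $g_v\in GL_2(\mathcal O_v)$ for all $v\notin S$. Then $X_x(k)$ is identified with the primitive vectors of $\Gamma=(g_v)_{v\in S}\mathcal O^2$, and
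$$H^\circ(P)=h(x)^2\|\xi\|^2/\det\Gamma.\tag{4.5}$$
We are free to multiply $\Gamma$ by a scalar.

### 4.3. Counting on a fibre

**Lemma 4.1.** *For $\mathfrak d\in\mathcal V(x)$ and $B>0$,*
$$\#\{P\in X_x(k):H_{\mathfrak d}(P)\le B\}\ll W(x)\big(1+B/h(x)^2\big).$$

*Proof.* By (4.5) and Lemma 3.1(b), it suffices to prove the following for $v\in S$: the measure $\nu_{x,v}$ is bounded by a constant times the maximum of $O(1+|\log\delta_v(x)|)$ standard measures.

Cover $\mathbb P^1(k_v)$ by finitely many compact sets over which $X$ is given by a ternary form $Q_x$. These forms lie in a compact set of forms of rank at least 2, and $|\det Q_x|_v\asymp\delta_v(x)$. Continuous metrics are comparable on compact sets, so $\nu_{x,v}\asymp\nu_{Q_x}$.

Diagonalise $Q_x$ by a matrix from a fixed compact subset of $GL_3(k_v)$. We reduce to $Q=y_1^2-ay_2^2-cy_0^2$, with $a$ in a fixed finite set and $|c|_v\asymp\delta_v(x)$.

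If $a$ is a square, (4.2) gives $\nu_Q\ll\max_b\mu^{(b)}$, where $|b|_v$ runs through a geometric progression from $|c|_v$ to 1. If $a$ is not a square, then $|y_1^2-ay_2^2|_v\asymp\max(|y_1|_v,|y_2|_v)^2$. The substitution $y_0'=by_0$ then moves $c$ into a fixed finite set and changes $\nu_Q$ by a bounded factor. In this case one standard measure suffices. ∎

**Lemma 4.2.** *Let $f\ge0$ be continuous on $X(k_S)$, and suppose that $\mathcal K=\pi(\operatorname{supp}f)$ is contained in $\mathcal G$. Put $\Phi(x)=\int f\,d\nu_{x,S}$. Let $x\in\mathbb P^1(k)\cap\mathcal K$ and $\mathfrak d\in\mathcal V(x)$. Then $X_x(k)\ne\emptyset$, and the following hold uniformly in $x$ and $\mathfrak d$.*

(a) *If $P\ne P'$, then $H_{\mathfrak d}(P)H_{\mathfrak d}(P')\gg h(x)^4$.*

(b) *As $\Theta=Bh(x)^{-4}\min_PH_{\mathfrak d}(P)\to\infty$,*
$$\sum_{P\in X_x(k),\ H_{\mathfrak d}(P)\le B}f(P)=\big(\gamma_S\Phi(x)+o(1)\big)\frac B{h(x)^2}.$$

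*Proof.* The conic has points at the places of $S$ because $x\in\mathcal K$. It has points at the other places because $\mathcal V(x)\ne\emptyset$. So it has a $k$-point.

Cover $\mathcal K$ by finitely many compact sets on which the isomorphisms $X_x\cong\mathbb P^1$ over $k_S$ can be chosen continuously in $x$. They carry $f$ to a function $f_x$ and $\nu_{x,S}$ to a measure $p_x\mu_S$. The pairs $(f_x,p_x)$ lie in a compact set of continuous functions, and $p_x\asymp1$.

Scale $\Gamma$ so that $\det\Gamma=h(x)^2/B$. By (4.5),
$$H_{\mathfrak d}(P)=B\|\xi\|^2/p_x([\xi]).$$
Part (a) now follows from Lemma 3.1(a). Also $\lambda_2(\Gamma)^2\asymp1/\Theta$, so $\det\Gamma\to0$ in (b).

The sum in (b) is the sum of $f_x([\xi])\mathbf 1[\|\xi\|^2\le p_x([\xi])]$ over primitive $\xi\in\Gamma$. Fix $\varepsilon>0$. Vectors with $\|\xi\|^2\le\varepsilon$ contribute $O(1+\varepsilon/\det\Gamma)$. On the remaining range, compactness lets us bound the summand above and below by members of a finite uniform family, with integrals differing by $O(\varepsilon)$. Apply Lemma 3.1(c) with $\Gamma_0=\Gamma$, use (3.1), and let $\varepsilon\to0$. ∎

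### 4.4. Hilbert symbols

For $I\subset\{1,\dots,r\}$ and $\xi\in\Omega$ with $[\xi]\in\mathcal G$, put
$$\psi_I(\xi)=\prod_{i\in I}\prod_{v\in S}\prod_{w\mid v}(\xi^{(i)}_v,a_i)_w ,$$
where $w$ runs over places of $k_i$. This function is locally constant. By Hilbert reciprocity it is $\mathcal O^\times$-invariant, and for a primitive representative $\xi$ of $x$ we have
$$\psi_I(\xi)=\prod_{i\in I}\chi_i(\mathfrak n_i(x)).\tag{4.6}$$
For $c\in k_S^\times$ we have $\psi_I(c\xi)=\psi_I(\xi)\prod_{v\in S}(c,a_I)_v$. So for $I\in\mathcal I$, the function $\psi_I$ is defined on $\mathcal G$.

Suppose $a_I$ is not a square. Take a generator $c_0$ of a prime of $\mathcal O$ that is inert in $k(\sqrt{a_I})$, and put $c=c_0/\iota(|c_0|)$. Then
$$|c|=1\quad\text{and}\quad\psi_I(c\xi)=-\psi_I(\xi).\tag{4.7}$$

For $v\notin S$, the classes $\mathcal A_I$ vanish on $X(k_v)$. On smooth fibres this follows from §4.2, since a local point forces $\chi(\mathfrak p)^e=1$. It then holds everywhere by continuity. Hence
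$$X(\mathbf A)^{\rm Br}=X_S^{\rm Br}\times\prod_{v\notin S}X(k_v)$$
for an open and closed set $X_S^{\rm Br}\subset X(k_S)$. Moreover, $\psi_I\circ\pi$ is the sign given by the Brauer–Manin pairing with $\mathcal A_I$. Define
$$\mathcal E(\Phi)=\sum_{I\in\mathcal I}\int_{\mathcal G}\Phi\,\psi_I\,d\mu_S .$$
For $f$ and $\Phi$ as in Lemma 4.2, orthogonality of characters and (4.1) give
$$\mathcal E(\Phi)=\#\mathcal I\int_{X_S^{\rm Br}}f\,d\tau_S.\tag{4.8}$$

## 5. Upper bounds for sums over the base

We need a Nair–Tenenbaum bound over $k$. For $k=\mathbb Q$, compare [BS2].

**Lemma 5.1.** *Let $f\ge0$ be a function on ideals of $\mathfrak O$ with $f(1)=1$. Suppose that $f(\mathfrak a\mathfrak b)\le f(\mathfrak a)\sigma_0(\mathfrak b)^A$ for coprime $\mathfrak a,\mathfrak b$. Then for $T\ge2$,*
$$\sum_{h(x)\le T}W(x)^2f(\mathfrak n(x))\ll_A\frac{T^2}{(\log T)^r}\,\Sigma,\qquad\text{where }\Sigma=\sum_{N\mathfrak a\le T}\frac{f(\mathfrak a)}{N\mathfrak a}.$$

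*Proof.* We may assume that $T$ is large and restrict to $T/2<h(x)\le T$. Since $\prod_{v\in S}\delta_v(x)\ge h(x)^{-n}$, we have $|\log\delta_v(x)|\ll\log T$. Split dyadically according to $\min_v\delta_v(x)$, putting all values below $T^{-1/2}$ in one class. It then suffices to prove, for $v\in S$ and $T^{-1/2}\le\delta\le1$, that
$$\sum_{\substack{T/2<h(x)\le T\\ \delta_v(x)\ll\delta}}f(\mathfrak n(x))\ll\delta T^2(\log T)^{-r}\Sigma .\tag{5.1}$$

*A sieve bound.* For small $\delta$, each such $x$ lies within $O(\delta)$ of one of at most four degenerate points $\theta\in k_v$. Fix one. Let $g$ be $\iota(T)^{-1}$ times the map $\xi\mapsto((\xi_1-\theta\xi_2)/b,\xi_2)$ at $v$, where $|b|_v\asymp\delta$. If $\delta\gg1$, take $g=\iota(T)^{-1}$.

Our points have $\|g\xi\|\asymp1$. So they are majorised by a weight $\varphi(g\xi)$, where $\varphi\ge0$ is a fixed smooth compactly supported function of the norm. Put $R=M(\varphi)/|\det g|\asymp\delta T^2$. For admissible $\mathfrak a$ we have $\lambda_1(g\Lambda_{\mathfrak a})\gg1/T$, and hence $\lambda_2(g\Lambda_{\mathfrak a})\ll N\mathfrak a/(\delta T)$. Lemma 3.1(c) gives
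$$\sum_{x:\ \mathfrak a\mid\mathfrak n(x)}\varphi(g\xi)=R\,\mathsf p(\mathfrak a)+O(RT^{-\eta/4})\qquad(N\mathfrak a\le T^{1/4}).\tag{5.2}$$

Put $Y=T^{\eta/20}$, and let $N\mathfrak a\le Y^2$ and $2\le y\le Y$. Apply an upper bound sieve of level $Y$, using the primes of $\mathcal O$ of norm at most $y$ that do not lie below $\mathfrak a$. Since $\sum_{N\mathfrak p\le y}\mathsf p(\mathfrak p)=r\log\log y+O(1)$, we find that the $x$ for which $\mathfrak a\mid\mathfrak n(x)$, and for which every prime factor of $\mathfrak n(x)$ of norm at most $y$ divides $\mathfrak a$, have total weight
$$\ll\frac R{N\mathfrak a\,(\log y)^r}\prod_{\mathfrak p\mid\mathfrak a}\Big(1+\frac C{N\mathfrak p}\Big).\tag{5.3}$$

*Decomposition.* Put $y_j=Y^{2^{-j}}$. Given $x$, let $j\ge0$ be least such that the part $\mathfrak a$ of $\mathfrak n(x)$ composed of primes of norm at most $y_j$ has $N\mathfrak a\le Y$. The cofactor has $O(2^j)$ prime factors with multiplicity, so $f(\mathfrak n(x))\le f(\mathfrak a)\exp(C_12^j)$. The case $j=0$ is acceptable by (5.3).

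If $j\ge1$, there is an ideal $\mathfrak b$, composed of primes with norms in $(y_j,y_j^2]$, such that $\mathfrak a\mathfrak b\mid\mathfrak n(x)$ and $Y<N(\mathfrak a\mathfrak b)\le Y^2$.

Suppose first that $y_j\ge\log T$. Put $\vartheta=(C_1+1)/\log y_j\le1/3$ and
$$G(\mathfrak c)=N\mathfrak c^{\vartheta}\prod_{\mathfrak p\mid\mathfrak c}(1+C/N\mathfrak p).$$
Apply (5.3) to $\mathfrak a\mathfrak b$ and insert the factor $(N(\mathfrak a\mathfrak b)/Y)^\vartheta\ge1$. The contribution of this $j$ is
$$\ll\frac{R\,2^{jr}e^{-2^j}}{(\log T)^r}\sum_{\mathfrak a}\frac{f(\mathfrak a)G(\mathfrak a)}{N\mathfrak a}\sum_{\mathfrak b}\frac{G(\mathfrak b)}{N\mathfrak b}.$$
The sum over $\mathfrak b$ is $O(1)$. Expand $G(\mathfrak a)=\prod_{\mathfrak p^e\|\mathfrak a}(1+(G(\mathfrak p^e)-1))$. By the hypothesis on $f$, the sum over $\mathfrak a$ is at most
$$\Sigma\prod_{N\mathfrak p\le y_j}\Big(1+\sum_{e\ge1}\frac{(e+1)^A(G(\mathfrak p^e)-1)}{N\mathfrak p^e}\Big)\ll\Sigma,$$
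because $G(\mathfrak p)-1\ll\vartheta\log N\mathfrak p+1/N\mathfrak p$. Summing over $j$ gives an acceptable bound.

Suppose now that $y_j<\log T$. Then $\mathfrak a\mathfrak b$ is composed of primes of norm at most $(\log T)^2$. Rankin's trick with exponent $1/3$ shows that the reciprocal norms of such ideals of norm greater than $Y$ sum to $O(Y^{-1/4})$. Together with (5.2) and the bound $f(\mathfrak n(x))\ll_\varepsilon T^\varepsilon$, this proves (5.1). ∎

By the prime ideal theorem and (2.1), Lemma 5.1 gives
$$\sum_{h(x)\le T}W(x)^2\varpi(\mathfrak n(x))\prod_{\mathfrak p\mid\mathfrak n(x)}(1+N\mathfrak p^{-1/2})\ll T^2(\log T)^{\rho-2},\tag{5.4}$$
$$\sum_{h(x)\le T}\sigma_0(\mathfrak n(x))^2\ll T^2(\log T)^{12}.\tag{5.5}$$

For an ideal $\mathfrak a$ of a number field and a ray class character $\chi'$, define the Hooley functions
$$\Delta(\mathfrak a,\chi')=\sup_{u\in\mathbb R,\ 0\le u'\le1}\Big|\sum_{\mathfrak d\mid\mathfrak a,\ e^u<N\mathfrak d\le e^{u+u'}}\chi'(\mathfrak d)\Big|,\qquad\Delta(\mathfrak a)=\Delta(\mathfrak a,1).$$
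We have $\Delta(\mathfrak a\mathfrak b,\chi')\le\Delta(\mathfrak a,\chi')\sigma_0(\mathfrak b)$ for coprime $\mathfrak a,\mathfrak b$. For $\chi'=1$ coprimality is not needed.

We quote [So, Theorems 1.1 and 1.2], which extend results of Tenenbaum and of de la Bretèche–Tenenbaum [BT1]; see also [BS1, §2]. *In any number field, for any non-trivial quadratic character $\chi'$ and any $\varepsilon>0$,*
$$\sum_{N\mathfrak a\le T}\Delta(\mathfrak a)\ll_\varepsilon T(\log T)^\varepsilon,\qquad\sum_{N\mathfrak a\le T}\Delta(\mathfrak a,\chi')^2\ll_\varepsilon T(\log T)^\varepsilon .$$
With Lemma 5.1 and partial summation, these give
$$\sum_{h(x)\le T}\prod_i\Delta(\mathfrak n_i(x))\ll_\varepsilon T^2(\log T)^\varepsilon,\tag{5.6}$$
$$\sum_{h(x)\le T}\prod_i\Delta(\mathfrak n_i(x),\chi_i)^2\ll_\varepsilon T^2(\log T)^\varepsilon\qquad\text{if }\rho=2.\tag{5.7}$$

## 6. The divisor sum

Define a function $b$ on ideals of $\mathfrak O$ by the Dirichlet convolution $\chi\mathsf p=(\chi/N)*b$. It is multiplicative over the places of $k$. The sum of $|b(\mathfrak m)|$ over $\mathfrak m\ne1$ supported above $v$ is $O(q_v^{-2})$, with an absolute constant. Hence $\sum|b(\mathfrak m)|<\infty$. Put
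$$\mathfrak S_S=\Big(\sum_{\mathfrak m}b(\mathfrak m)\Big)\prod_iL_S^*(1,\chi_i).$$
By (2.1) and (3.1),
$$\frac{2\gamma_S^2\mathfrak S_S}{L_S^*(1,\operatorname{Pic}\overline X)}\longrightarrow\frac12\qquad\text{as }S\text{ exhausts the places of }k.\tag{6.1}$$

**Proposition 6.1.** *Let $\Phi$ be smooth, locally constant at the finite places, and compactly supported in $\mathcal G$. Let $w\in C_c^\infty(0,\infty)$. Let $G_i$ be a polynomial for each split $i$. As $T\to\infty$,*
$$\sum_x\Phi(x)\,w\Big(\frac{h(x)^2}{T^2}\Big)\sum_{\mathfrak d\in\mathcal V(x)}\prod_{i\ \rm split}G_i\Big(\frac{\log N\mathfrak d_i}{\log T}\Big)=(c+o(1))\,T^2(\log T)^{\rho-2},$$
*where*
$$c=\gamma_S\mathfrak S_S\,\mathcal E(\Phi)\int_0^\infty w\ \prod_{i\ \rm split}\int_0^{n_i}G_i .$$

*Proof.* Put $G_i=1$ for non-split $i$. The inner sum equals
$$\sum_{\mathfrak d\mathfrak e=\mathfrak n(x)}\chi(\mathfrak d)\prod_iG_i\Big(\frac{\log N\mathfrak d_i}{\log T}\Big).$$
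Put $u_i=\log(N\mathfrak d_i/N\mathfrak e_i)$, so that $N\mathfrak d_i\asymp T^{n_i/2}e^{u_i/2}$. Let $\ell=10^{-3}\log\log T$. Let $\kappa(u)$ be 1 for $|u|\le\ell-1$, be 0 for $|u|\ge\ell$, and be linear in between. We split the sum into a central part, with weight $\prod\kappa(u_i)$, and an outer part, with weight $1-\prod\kappa(u_i)$.

**Step 1: the central part is negligible.** By (5.6) it is $O(\ell^rT^2(\log T)^\varepsilon)$. This suffices if $\rho>2$, so suppose $\rho=2$.

Let $\omega_2(\mathfrak a)=\sum_{\mathfrak p}\min(2,\operatorname{ord}_{\mathfrak p}\mathfrak a)$. Apply Lemma 5.1 to the function $(3/2)^{\omega_2(\mathfrak a_1)}$. It shows that the number of relevant $x$ with $\omega_2(\mathfrak n_1(x))>\frac32\log\log T$ is
$$\ll T^2(\log T)^{\frac12-\frac32\log\frac32}\ll T^2(\log T)^{-0.1}.$$
By partial summation, the central sum for a given $x$ is $O(\ell^r\prod_i\Delta(\mathfrak n_i(x),\chi_i))$. Cauchy's inequality and (5.7) show that these $x$ contribute $o(T^2)$.

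For the other $x$ we estimate trivially. Since $\omega(\mathfrak d_1)+\omega(\mathfrak e_1)\le\omega_2(\mathfrak n_1(x))$, we may assume by symmetry that $\omega(\mathfrak d_1)\le\frac34\log\log T$. We use the standard bound $\sum_{N\mathfrak d_1\le Y}(3/4)^{\omega(\mathfrak d_1)}\ll Y(\log Y)^{-1/4}$. The number of possible $\mathfrak d$ is then
$$\ll T^{n/2}e^{2\ell}(\log T)^{-\frac14+\frac34\log\frac43}\ll T^{n/2}e^{2\ell}(\log T)^{-0.03}.$$
By Lemma 3.1(b), each of them divides $\mathfrak n(x)$ for $O(1+T^2/N\mathfrak d)=O(T^{2-n/2}e^{2\ell})$ relevant $x$. Here we use $n\le4$. Since $e^{4\ell}=(\log T)^{0.004}$, the total is $o(T^2)$.

**Step 2: switching divisors.** Let $\sigma(u)$ be 1 for $u\le-1$, be 0 for $u\ge1$, and be linear in between. Insert $1=\prod_i(\sigma(u_i)+\sigma(-u_i))$ in the outer part and expand. In each term, let $I$ be the set of $i$ for which $\sigma(-u_i)$ was chosen, and interchange $\mathfrak d_i$ and $\mathfrak e_i$ for $i\in I$. By (4.6), the outer part equals
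$$\sum_I\ \sum_{\mathfrak d\text{ admissible}}\chi(\mathfrak d)\sum_{\substack{\xi\in\Lambda_{\mathfrak d}\\ \text{primitive in }\mathcal O^2}}\varphi_{I,\mathfrak d}(\iota(T)^{-1}\xi),\tag{6.2}$$
where
$$\varphi_{I,\mathfrak d}(\zeta)=\Phi([\zeta])\,w(\|\zeta\|^2)\,\psi_I(\zeta)\Big(1-\prod_i\kappa(u_i)\Big)\prod_i\sigma(u_i)\,G_i\Big(\frac{\log N\mathfrak d_i-\mathbf 1_{i\in I}\,u_i}{\log T}\Big)$$
and now $u_i=2\log N\mathfrak d_i-n_i\log T-\log|N\zeta^{(i)}|$.

These functions form a uniform family as $T$, $I$ and $\mathfrak d$ vary. They vanish unless
$$N\mathfrak d_i\ll T^{n_i/2}\text{ for all }i,\qquad N\mathfrak d\ll T^2e^{-\ell/2}.\tag{6.3}$$

**Step 3: level of distribution.** We claim that the innermost sum in (6.2) can be replaced by $T^2\mathsf p(\mathfrak d)M(\varphi_{I,\mathfrak d})$, with total error $o(T^2)$.

Consider a dyadic box $D_i\le N\mathfrak d_i<2D_i$, and write $D=\prod D_i=T^2/J$. By (6.3), $J\gg e^{\ell/2}$, and each value of $J$ arises from $O((\log J)^r)$ boxes.

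Let $m(\mathfrak d)=\lambda_1(\Lambda_{\mathfrak d})$. Write a shortest vector as $c\xi$, with $\xi$ primitive in $\mathcal O^2$. The lattice $\iota(T)^{-1}\Lambda_{\mathfrak d}$ has determinant $\asymp1/J$, and
$$\lambda_2=\frac{N\mathfrak d}{T\,m(\mathfrak d)}.$$
Put $m_0=D^{1/2}J^{-1/4}$. There are three cases.

(i) *$m(\mathfrak d)>m_0$.* Then $\lambda_2\ll J^{-1/4}$.

(ii) *$\xi^{(i)}=0$ for some $i$.* Then $n_i=1$, and $\xi^{(j)}$ is a unit for $j\ne i$. So $\mathfrak d_j\mid c$ for all $j\neq i$, and admissibility gives $m(\mathfrak d)\ge|c|\ge N\mathfrak d/N\mathfrak d_i$. Hence $\lambda_2\le N\mathfrak d_i/T\ll T^{-1/2}\le J^{-1/4}$.

In these two cases Lemma 3.1(c) bounds the total error from the box by
$$\ll_\varepsilon J^{1-\eta/4}\sum_{\mathfrak d}(1+\varepsilon)^{\omega(\mathfrak d)}\ll_\varepsilon T^2J^{-\eta/4}(\log T)^{4\varepsilon}.$$

(iii) *Neither (i) nor (ii) holds.* Then $\mathfrak d\mid c\,\mathfrak n(x)$ for some $x$ with smooth fibre and $|c|h(x)\le m_0$. By (5.6), the number of such $\mathfrak d$ in the box is
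$$\ll\sum_{|c|\le m_0}\sigma_0(c\mathcal O)^4\sum_{h(x)\le m_0/|c|}\prod_i\Delta(\mathfrak n_i(x))\ll_\varepsilon m_0^2(\log T)^\varepsilon .$$
By Lemma 3.1(b), each gives an error $O(J)$. The total is $O_\varepsilon(T^2J^{-1/2}(\log T)^\varepsilon)$.

Since $J$ is at least a fixed positive power of $\log T$, the claim follows on summing over the boxes and taking $\varepsilon$ small.

**Step 4: the main term.** Move the sum over $\mathfrak d$ inside the integral defining $M$, and fix $\zeta$. We obtain a difference of two sums of the form
$$\sum_{\mathfrak d}\chi(\mathfrak d)\mathsf p(\mathfrak d)\prod_iw_i(N\mathfrak d_i)=\sum_{\mathfrak m}b(\mathfrak m)\prod_i\sum_{\mathfrak a_i}\frac{\chi_i(\mathfrak a_i)}{N\mathfrak a_i}\,w_i(N\mathfrak m_iN\mathfrak a_i).$$
In the first, $w_i=\sigma G_i$. In the second, $w_i=\kappa\sigma G_i$. All the $w_i$ have bounded size and total variation on $[1,\infty)$, and they vanish beyond $O(T^{n_i/2})$.

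By partial summation, the sum over $\mathfrak a_i$ is $O(1)$ for non-split $i$ and $O(\log T)$ for split $i$, uniformly in $\mathfrak m$ and $\zeta$. For fixed $\mathfrak m$ it behaves as follows.

- For non-split $i$, it tends to $L_S(1,\chi_i)$ in the first sum and to $0$ in the second. This is because $w_i$ equals 1, respectively 0, on $[1,T^{1/3}]$.
- For split $i$, in the first sum it is $(L_S^*(1,\chi_i)\int G_i+o(1))\log T$. The integral is over $[0,n_i/2]$ if $i\notin I$, and over $[n_i/2,n_i]$ if $i\in I$. In the second sum it is $O(\ell)$.

Apply dominated convergence, and sum over the split part of $I$, on which $\psi_I$ does not depend. Then (6.2), divided by $T^2(\log T)^{\rho-2}$, tends to
$$\mathfrak S_S\prod_{i\ \rm split}\int_0^{n_i}G_i\ \cdot\sum_{I\subset\{\text{non-split indices}\}}M\big(\Phi([\zeta])w(\|\zeta\|^2)\psi_I(\zeta)\big).$$
The terms with $I\notin\mathcal I$ vanish by (4.7). The others are evaluated by (3.1). ∎

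From now on put
$$\mathcal L=\log B,\qquad B'=B\mathcal L^{-50}.$$
Let $y_{x,\mathfrak d}$ be the point of the hyperplane $y(-K_X)=1$ with coordinates $t=\log h(x)/\mathcal L$ and $t_i=\log N\mathfrak d_i/\mathcal L$.

**Corollary 6.2.** *Let $\Phi\ge0$ be continuous and compactly supported in $\mathcal G$. Let $\mathcal Q$ be a subset of the hyperplane whose boundary has measure zero. Then*
$$\frac1{\mathcal L^{\rho-1}}\sum_{h(x)^2\le B'}\frac{\Phi(x)}{h(x)^2}\#\{\mathfrak d\in\mathcal V(x):y_{x,\mathfrak d}\in\mathcal Q\}\longrightarrow2\gamma_S\mathfrak S_S\,\mathcal E(\Phi)\operatorname{Leb}(\mathcal Q\cap\mathcal C).$$

*Proof.* By approximation from above and below, we may assume that $\Phi$ is smooth. As a function of $\mathcal Q$, the left side is a positive measure supported in a fixed compact set. So it suffices to prove convergence of its moments.

Choose $w_0\in C_c^\infty(0,\infty)$ with $\sum_{m\in\mathbb Z}w_0(u/4^m)=1$. Apply Proposition 6.1 with $T=2^m$, monomials $G_i$, and $w(u)=w_0(u)/u$, for which $\int w=2\log2$. By (5.4), the $O(\log\mathcal L)$ values of $m$ at either end of the range $1\ll T\ll\sqrt B$ are negligible. The remaining sum over $m$ is a Riemann sum in $t=m\log2/\mathcal L\in[0,\frac12]$. It converges to the corresponding moment of the measure on the right. ∎

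## 7. The count for one fibration

Every $P\in X_x(k)$ has $H(P)=H_{\mathfrak d(P)}(P)$. So Lemma 4.1 and (5.4) give, for $1\le T\ll\sqrt B$,
$$\#\{P\in U_\pi(k):H(P)\le B,\ T\le h(\pi P)<2T\}\ll B\mathcal L^{\rho-2}.\tag{7.1}$$

On a Châtelet surface, $-K_X-2F=Z_++Z_-$ is effective and has no $k$-points. Hence $H(P)\gg h(\pi P)^2$.

On a quartic del Pezzo surface, $-K_X-F$ is the fibre class of a second conic bundle $\pi'$. Hence $H(P)\asymp h(\pi P)h(\pi'P)$, and a point of height at most $B$ has $h(\pi P)^2\ll B$ or $h(\pi'P)^2\ll B$.

In both cases (7.1) implies
$$\#\{P\in U(k):H(P)\le B\}\ll B\mathcal L^{\rho-1}\ll B\mathcal L^5.\tag{7.2}$$
For the surfaces of Theorem B, this bound is [HL, Theorem 1.1].

Let $N_\pi(f,B)$ be the sum of $f(P)$ over $P\in U_\pi(k)$ with $H(P)\le B$ and $h(\pi P)^2\le B'$.

**Proposition 7.1.** *For every continuous $f$ on $X(\mathbf A)$,*
$$\frac{N_\pi(f,B)}{B\mathcal L^{\rho-1}}\longrightarrow\beta(X)\operatorname{vol}(\mathcal P_\pi)\int_{X(\mathbf A)^{\rm Br}}f\,d\tau .$$

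*Proof.* By (7.2), linearity and the Stone–Weierstrass theorem, we may assume that $0\le f\le1$ and that $f$ depends on finitely many places. Let $q_0$ be large. Let $S$ contain these places, the set $S_0$, and all $v$ with $q_v\le q_0$. Put
$$N_S^*(f,B)=\sum_{h(x)^2\le B'}\sum_{\mathfrak d\in\mathcal V(x)}N_{x,\mathfrak d},\qquad N_{x,\mathfrak d}=\sum_{\substack{P\in X_x(k)\cap U_\pi\\ H_{\mathfrak d}(P)\le B}}f(P).$$

**Step 1: comparison with $N_\pi$.** We show that
$$0\le N_S^*(f,B)-N_\pi(f,B)\ll(q_0^{-1/2}+\mathcal L^{-50})B\mathcal L^{\rho-1},\tag{7.3}$$
with an implied constant *independent of $S$*.

The difference counts pairs $(P,\mathfrak d)$ with $\mathfrak d\ne\mathfrak d(P)$ and $H_{\mathfrak d}(P)\le B$. Extend $\mathfrak d$ to a divisor defined relative to $S_0$, by giving it exponent $j_{\mathfrak p}(P)$ at the primes above $S\smallsetminus S_0$. This does not change $H_{\mathfrak d}(P)$.

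At some $\mathfrak p$ with $N\mathfrak p>q_0$, the exponent of $\mathfrak d$ differs from $j_{\mathfrak p}(P)$. Move it one step towards $j_{\mathfrak p}(P)$. By (4.4), the new divisor $\mathfrak d'$ satisfies $H_{\mathfrak d'}(P)\le B/N\mathfrak p$. At most two $\mathfrak d$ give the same pair $(\mathfrak d',\mathfrak p)$. By Lemma 4.1 for $S_0$, the difference is
$$\ll\sum_{h(x)^2\le B'}W(x)\varpi(\mathfrak n(x))\sum_{\substack{\mathfrak p\mid\mathfrak n(x)\\ N\mathfrak p>q_0}}\Big(1+\frac B{N\mathfrak p\,h(x)^2}\Big),$$
where everything is now defined relative to $S_0$. The inner sum is
$$\ll\mathcal L+q_0^{-1/2}\frac{B}{h(x)^2}\prod_{\mathfrak p\mid\mathfrak n(x)}(1+N\mathfrak p^{-1/2}).$$
So (7.3) follows from (5.4).

**Step 2: evaluation of $N_S^*$.** We show that, for fixed $S$,
$$\frac{N_S^*(f,B)}{B\mathcal L^{\rho-1}}\longrightarrow2\gamma_S^2\mathfrak S_S\,\#\mathcal I\cdot\operatorname{Leb}(\mathcal P_\pi)\int_{X_S^{\rm Br}}f\,d\tau_S.\tag{7.4}$$

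By Lemma 4.1 and (5.4), the $x$ with $W(x)>A$ contribute $O(A^{-1}B\mathcal L^{\rho-1})$. The degenerate fibres have measure zero. We may therefore assume that $\mathcal K=\pi(\operatorname{supp}f)$ lies in $\mathcal G$. Let $\Phi$ be as in Lemma 4.2. It is continuous, since $\pi$ is a proper submersion over $\mathcal G$. Only $x\in\mathcal K$ contribute, and for them
$$N_{x,\mathfrak d}\ll B/h(x)^2.\tag{7.5}$$

*Small points off the lines.* Call $x$ *exceptional* if some $P\in X_x(k)\cap U_\pi$ has $H(P)\le h(x)^2\mathcal L^{-25}$. By (7.2), there are $O(T^2\mathcal L^{-20})$ exceptional $x$ with $T\le h(x)<2T$. By Cauchy's inequality and (5.5), they account for $O(T^2\mathcal L^{-4})$ pairs $(x,\mathfrak d)$. So the sum of $B/h(x)^2$ over all exceptional pairs is $O(B\mathcal L^{-3})$. We may ignore these pairs, both in $N_S^*$ and in the main term.

*Points on the lines.* Let $Z\in\mathcal Z$, and let $P_Z$ be its point on $X_x$. All indices are then split, and $H(P_Z)\asymp h(x)$. At each $\mathfrak p\mid\mathfrak n(x)$, the point $P_Z$ reduces to a smooth point of the component that $Z$ meets. By (4.4) and our choice of coordinates in §4.2,
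$$H_{\mathfrak d}(P_Z)\asymp h(x)\prod_{Z\cap E_i=\emptyset}N\mathfrak d_i\prod_{Z\cap E_i\ne\emptyset}\frac{h(x)^{n_i}}{N\mathfrak d_i}=h(x)\,B^{y_{x,\mathfrak d}(D_Z)}.$$
Now (2.3) gives the key relation
$$\frac{B\,H_{\mathfrak d}(P_Z)}{h(x)^4}\asymp B^{2y_{x,\mathfrak d}(Z)}.\tag{7.6}$$

Fix $\varepsilon>0$. A non-exceptional pair $(x,\mathfrak d)$ falls into one of three cases.

1. *$y_{x,\mathfrak d}(Z)>\varepsilon$ for all $Z\in\mathcal Z$.* This always holds if $\mathcal Z$ is empty. For $P\in X_x(k)\cap U_\pi$ we have
$$BH_{\mathfrak d}(P)/h(x)^4\ge B\mathcal L^{-25}/h(x)^2\ge\mathcal L^{25}.$$
Together with (7.6), this shows that $\Theta\to\infty$ uniformly. The $O(1)$ points $P_Z$ are negligible, because $B/h(x)^2\ge\mathcal L^{50}$. So Lemma 4.2(b) gives $N_{x,\mathfrak d}=(\gamma_S\Phi(x)+o(1))B/h(x)^2$.

2. *$y_{x,\mathfrak d}(Z)<-\varepsilon$ for some $Z$.* By (7.6) and Lemma 4.2(a), every $P\ne P_Z$ has $H_{\mathfrak d}(P)\gg B^{1+2\varepsilon}$. So $N_{x,\mathfrak d}=0$ for large $B$.

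3. *Neither of these holds.* Then $|y_{x,\mathfrak d}(Z)|\le\varepsilon$ for some $Z$. This condition defines a subset of $\mathcal C$ of measure $O(\varepsilon)$. Apply (7.5), and Corollary 6.2 with a function majorising $\mathbf 1_{\mathcal K}$. These pairs contribute $O((\varepsilon+o(1))B\mathcal L^{\rho-1})$.

Sum the first case using Corollary 6.2, let $\varepsilon\to0$, and apply (4.8). This proves (7.4).

**Step 3: letting $S$ grow.** Let $q_0\to\infty$. The product defining $\tau$ converges, so
$$L_S^*(1,\operatorname{Pic}\overline X)\int_{X_S^{\rm Br}}f\,d\tau_S\longrightarrow\int_{X(\mathbf A)^{\rm Br}}f\,d\tau .$$
By (6.1) and (2.2), the right side of (7.4) tends to the limit claimed in the proposition. The proposition now follows from (7.3). ∎

## 8. Proofs of the theorems

By (7.1), the number of $P\in U_\pi(k)$ with $H(P)\le B$ and $B'<h(\pi P)^2\ll B$ is
$$O(B\mathcal L^{\rho-2}\log\mathcal L)=o(B\mathcal L^{\rho-1}).\tag{8.1}$$

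**Proof of Theorem A.** For a Châtelet surface, every point counted has $h(\pi P)^2\ll B$. The theorem follows from (8.1), Proposition 7.1 and the equality $\mathcal P_\pi=\mathcal P$.

For a quartic del Pezzo surface, every point counted has $h(\pi P)^2\ll B$ or $h(\pi'P)^2\ll B$. A point counted by both $N_\pi$ and $N_{\pi'}$ has $H(P)\ll B'$, and such points are negligible by (7.2). Applying (8.1) to both fibrations gives
$$\sum_{P\in U(k),\ H(P)\le B}f(P)=N_\pi(f,B)+N_{\pi'}(f,B)+o(B\mathcal L^{\rho-1}).$$
By Lemma 2.1, $\mathcal P_\pi=\mathcal P\cap\{y(F)\le\frac12\}$ and $\mathcal P_{\pi'}=\mathcal P\cap\{y(F)\ge\frac12\}$. Their volumes add up to $\alpha(X)$. Proposition 7.1 completes the proof. ∎

**Proof of Theorem B.** Here $X$ is rational, so $\beta(X)=1$ and $X(\mathbf A)^{\rm Br}=X(\mathbf A)$. Write $H(P)=H_1(P)h(\pi P)$, where $H_1$ is the height on $\mathbb P^2$. By [HL, Theorem 1.3], the number of $P\in U(\mathbb Q)$ with $H(P)\le B$ and $H_1(P)\le h(\pi P)$ is asymptotic to
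$$\frac{2^{1-\rho}}{3(\rho-1)!}\,\tau(X(\mathbf A))\,B\mathcal L^{\rho-1}.$$
The remaining points have $h(\pi P)^2\ll B$. By (8.1) and (7.2), their number is $N_\pi(1,B)+o(B\mathcal L^{\rho-1})$. This is unaffected by the change of coordinate in §2, which alters $h$ only by a bounded factor.

By Proposition 7.1 and Lemma 2.1, it remains to check that
$$\operatorname{vol}(\mathcal P\cap\{t\ge\tfrac12\})=\frac{2^{1-\rho}}{3(\rho-1)!}.$$
Let $M_1,\dots,M_{\rho-1}$ be the $\mathbb Q$-irreducible exceptional divisors of $X\to\mathbb P^2$. Together with $-K_X$ they span a subgroup of index 3 in $\operatorname{Pic}X$. Put $m=\sum_jy(M_j)$. Then $t=(2-m)/3$, so $t\ge\frac12$ means $m\le\frac12$.

If all $y(M_j)\ge0$, the value of $y$ on each of the other six lines is at least $(1+m)/3-m$. This is non-negative for $m\le\frac12$. The region is therefore the simplex $\{y(M_j)\ge0,\ m\le\frac12\}$, which has the required volume. ∎

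**Example.** For a split quartic surface, the eight lines in $\mathcal Z$ cut eight corners from the cube $[0,t]^4$. The corners have disjoint interiors and edge length $\max(0,3t-1)$. Hence
$$\operatorname{vol}\mathcal P_\pi+\operatorname{vol}\mathcal P_{\pi'}=\int_0^{1/2}t^4\,dt-8\int_{1/3}^{1/2}\frac{(3t-1)^4}{24}\,dt=\frac1{160}-\frac1{1440}=\frac1{180},$$
which is the known value of $\alpha(X)$.

## References

[BB1] R. de la Bretèche, T. D. Browning, *Manin's conjecture for quartic del Pezzo surfaces with a conic fibration*, Duke Math. J. 160 (2011).

[BB2] R. de la Bretèche, T. D. Browning, *Binary forms as sums of two squares and Châtelet surfaces*, Israel J. Math. 191 (2012).

[BBP] R. de la Bretèche, T. D. Browning, E. Peyre, *On Manin's conjecture for a family of Châtelet surfaces*, Ann. of Math. 175 (2012).

[BT1] R. de la Bretèche, G. Tenenbaum, *Oscillations localisées sur les diviseurs*, J. London Math. Soc. 85 (2012).

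[BT2] R. de la Bretèche, G. Tenenbaum, *Sur la conjecture de Manin pour certaines surfaces de Châtelet*, J. Inst. Math. Jussieu 12 (2013).

[B] T. D. Browning, *Linear growth for Châtelet surfaces*, Math. Ann. 346 (2010).

[BS1] T. D. Browning, E. Sofos, *Counting rational points on quartic del Pezzo surfaces with a rational conic*, Math. Ann. 373 (2019), 977–1016.

[BS2] T. D. Browning, E. Sofos, *Averages of arithmetic functions over principal ideals*, arXiv:1706.04331.

[CS] J.-L. Colliot-Thélène, A. N. Skorobogatov, *The Brauer–Grothendieck group*, Springer, 2021.

[Da] S. Daniel, *On the divisor-sum problem for binary forms*, J. reine angew. Math. 507 (1999).

[DLTT] R. Das, B. Lehmann, S. Tanimoto, P. Tosteson, *Homological stability and Manin's conjecture for rational curves on quartic del Pezzo surfaces*, arXiv:2506.17071.

[DJT] U. Derenthal, M. Joyce, Z. Teitler, *The nef cone volume of generalized del Pezzo surfaces*, Algebra Number Theory 2 (2008).

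[De] K. Destagnol, *La conjecture de Manin pour certaines surfaces de Châtelet*, arXiv:1509.07060.

[FMT] J. Franke, Yu. I. Manin, Y. Tschinkel, *Rational points of bounded height on Fano varieties*, Invent. Math. 95 (1989).

[FLS] C. Frei, D. Loughran, E. Sofos, *Rational points of bounded height on general conic bundle surfaces*, Proc. London Math. Soc. 117 (2018).

[H] D. R. Heath-Brown, *The distribution of rational points on conics*, Acta Arith. 209 (2023).

[HL] D. R. Heath-Brown, D. Loughran, *Manin's conjecture for quintic del Pezzo surfaces with a conic bundle structure*, arXiv:2506.02829.

[NT] M. Nair, G. Tenenbaum, *Short sums of certain arithmetic functions*, Acta Math. 180 (1998).

[P] E. Peyre, *Hauteurs et mesures de Tamagawa sur les variétés de Fano*, Duke Math. J. 79 (1995).

[Sh] P. Shiu, *A Brun–Titchmarsh theorem for multiplicative functions*, J. reine angew. Math. 313 (1980).

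[So] E. Sofos, *Twists of Hooley's Δ-function over number fields*, arXiv:1609.09002.

[W] K. Woo, *On Manin's conjecture for Châtelet surfaces*, arXiv:2409.17381.
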